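# Ample cotangent bundles without negatively curved metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ we find complete intersections with ample cotangent bundle that carry no Hermitian metric of nonpositive holomorphic bisectional curvature. They form a Euclidean open set in every sufficiently large multidegree. This disproves Griffiths' conjecture for cotangent bundles and answers a question of Du and Xie. It also shows that the existence of a Kähler metric of negative bisectional curvature is not invariant under $\operatorname{Aut}(\mathbb C)$. In every dimension $n\ge4$ we construct a projective manifold that has a Hermitian metric of negative bisectional curvature but no Kähler metric of nonpositive holomorphic sectional curvature.

## 1. Introduction

Write HBC and HSC for the holomorphic bisectional and sectional curvatures of the Chern connection. For a compact complex manifold $X$,

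$$
\exists\ \text{Kähler metric with HBC}<0
\ \Longrightarrow\
\exists\ \text{Hermitian metric with HBC}<0
\ \Longrightarrow\
\Omega^1_X\ \text{is ample}.
$$

For curves the three conditions are equivalent. We show that in general neither implication can be reversed.

### Previous results

The converse of the second implication is the cotangent case of Griffiths' conjecture [Gr] that ample bundles carry Griffiths-positive metrics. Du and Xie [DX] recently disproved the general conjecture with a rank-two bundle on an abelian surface. Further counterexamples live on Hirzebruch surfaces [St]. None of these is a cotangent bundle. Du and Xie raise the cotangent case, and ask in [DX, Question 5.1] whether a general complete intersection of large multidegree, with codimension at least its dimension, has Griffiths-positive cotangent bundle.

For complete intersections $X\subset\mathbb P^{N}$ of dimension $n$, codimension $c$ and multidegree $(d_1,\dots,d_c)$, we use two known theorems.

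* **Ampleness.** If $c\ge n$ and all $d_i\ge N^{N^2}$, then $\Omega^1_X$ is ample for Zariski-general $X$ (Xie [Xi]; see also Brotbek–Darondeau [BD]). For surfaces in $\mathbb P^4$ it suffices that $d_1,d_2\ge35$ (Brotbek [Br]).
* **Negative curvature.** If $N\ge4n-1$, then for every large $d$ there is a smooth $X$ of multidegree $(d,\dots,d)$ on which the Fubini–Study metric induces a metric with $\mathrm{HBC}<0$ (Mohsen [Mo]).

In the negative direction, Demailly [De] found hyperbolic surfaces with no Hermitian metric of negative HSC. Broder and Gaussier [BG] found surfaces with Hermitian $\mathrm{HSC}<0$ and no metric with $\mathrm{HBC}\le0$. Wan [Wa] found a threefold, fibred with negatively curved base and fibres, with no Kähler metric of negative HBC. In all these examples $\Omega_X^1$ fails to be ample.

Comparing Hermitian with Kähler metrics, [BG] gives surfaces with Hermitian $\mathrm{HSC}<0$ whose Kähler–Einstein metric does not have $\mathrm{HSC}<0$. That result does not exclude other Kähler metrics.

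### New results

Fix $n\ge2$, $c\ge1$ and $d_1,\dots,d_c\ge1$. Let $\mathcal P$ be the Zariski open subset of $\bigoplus_iH^0(\mathbb P^{n+c},\mathcal O(d_i))$ that parametrizes smooth complete intersections.

**Theorem A.** *There is a nonempty Euclidean open set $\mathcal U\subset\mathcal P$ such that no member of $\mathcal U$ admits a Hermitian metric with $\mathrm{HBC}\le0$.*

*Consequently, in every dimension $n\ge2$ there are smooth complete intersections, defined over $\mathbb Q$, whose cotangent bundle is ample but has no Griffiths-semipositive metric. Such surfaces exist in $\mathbb P^4$ in every bidegree with $d_1,d_2\ge35$.*

Since $\mathcal U$ meets every nonempty Zariski open set, the answer to [DX, Question 5.1] is negative in every dimension $n\ge2$, every codimension and every multidegree.

**Corollary B.** *For every $n\ge2$ there are smooth projective $n$-folds $X$ and $X'$, conjugate under an automorphism of $\mathbb C$, such that $X$ has a Kähler metric with $\mathrm{HBC}<0$ and $X'$ has no Hermitian metric with $\mathrm{HBC}\le0$. They are deformation equivalent through manifolds with ample cotangent bundle.*

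Thus no condition on the abstract scheme underlying $X$ can characterize the existence of a metric of negative bisectional curvature.

**Theorem C.** *For every $n\ge4$ there is a smooth projective $n$-fold that has a Hermitian metric with $\mathrm{HBC}<0$ but no Kähler metric with $\mathrm{HSC}\le0$. It does not even have a pluriclosed metric ($\partial\bar\partial\omega=0$) with $\mathrm{HSC}\le0$.*

So on projective manifolds the Hermitian and Kähler existence problems differ, both for HBC and for HSC. Moreover, an ample cotangent bundle does not yield a Kähler metric of negative HSC.

We do not decide Theorem C in dimensions 2 and 3. Nor do we decide whether an ample cotangent bundle yields a *Hermitian* metric of negative HSC.

### Sources of the method

Both proofs start from Wan's paper [Wa]. His obstruction is a holomorphic section of the tangent bundle along a compact curve, created by a ramified cover [Wa, Lemmas 1.2–1.3]. That obstruction also destroys ampleness, and it can disappear under deformation. We use a *covering family* of such curves, coming from the ramified cover $(\mathbb P^1)^n\to\mathbb P^n$. It excludes even degenerate and discontinuous seminegative metrics, and this stronger property is open under deformation. Combining an open obstruction with the Zariski openness of ampleness is the strategy of [DX]. The hyperplane arrangements we use are classical; see [DK].

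For Theorem C we adapt Wan's method of repairing the pullback of a negatively curved metric along a locus with negative normal bundle [Wa, Lemma 1.1 and Proposition 1.6]. We apply it along a contracted surface. There a Hermitian repair exists, while the cohomology of the ambient manifold rules out every Kähler metric with $\mathrm{HSC}\le0$.

## 2. Plurisubharmonic forms

Hermitian forms are linear in the first variable, and "psh" means plurisubharmonic. For a local holomorphic section $s$ of a Hermitian holomorphic bundle $(E,h)$,

$$
\partial_u\partial_{\bar u}\,h(s,s)=|\nabla_us|^2-R(u,\bar u,s,\bar s).\tag{1}
$$

A metric on $X$ has $\mathrm{HBC}<0$ (resp. $\le0$) exactly when $T_X$ is Griffiths negative (resp. seminegative). Curvature decreases in holomorphic subbundles. Hence negativity and nonpositivity of HBC and HSC pass to immersed submanifolds.

The following is a variant of the singular metrics of Berndtsson–Păun [BP], in which the determinant may vanish identically.

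**Definition.** A *psh form* on a holomorphic vector bundle $E$ is a measurable, locally bounded field $h$ of positive semidefinite Hermitian forms, taken modulo null sets, such that $i\partial\bar\partial\,h(s,s)\ge0$ as a current for every local holomorphic section $s$.

We identify $h(s,s)$ with its psh representative. By (1), a Griffiths-seminegative metric is a psh form. Sums of psh forms are psh, and so are weak limits of locally uniformly bounded sequences. By the removable singularity theorem, a locally bounded form that is psh off a proper analytic subset is psh everywhere.

**Lemma 1.** *Let $\mathcal X\to B$ be a proper holomorphic submersion, and let $E$ be a holomorphic bundle on $\mathcal X$ with a smooth metric $g$. Let $b_k\to b$, and let $h_k$ be psh forms on $E|_{X_{b_k}}$ with $\operatorname{ess\,sup}\operatorname{tr}_gh_k=1$. Then a subsequence converges weakly, in local product charts, to a nonzero psh form on $E|_{X_b}$.*

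*Proof.* Let $\mathbb B_r$ denote the ball of radius $r$. Choose finitely many product charts $\mathbb B_3\times B'$, with holomorphic frames $(e_i)$ of $E$, such that the sets $\mathbb B_1\times B'$ cover all fibres near $X_b$.

The coefficients of $h_k$ are locally uniformly bounded, so a subsequence converges weak-$*$ in $L^\infty_{\rm loc}(\mathbb B_3)$ in every chart. The limits are psh forms. They patch together, because the transition maps at $b_k$ converge smoothly to those at $b$.

After passing to a further subsequence, there is one chart in which the psh functions $u_k=\sum_ih_k(e_i,e_i)$ satisfy $\sup_{\mathbb B_1}u_k\ge c_0>0$. The sub-mean value inequality gives $\int_{\mathbb B_2}u_k\ge c_0\operatorname{vol}(\mathbb B_1)$. So the limit is nonzero. ∎

## 3. A vanishing theorem on projective space

View $\mathbb P^n$ as the space of nonzero polynomials $x(T)$ of degree at most $n$, up to scale. For a finite set $\Sigma\subset\mathbb C$, consider the union of hyperplanes

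$$D=\bigcup_{a\in\Sigma}\{x:\ x(a)=0\}.$$

**Proposition 2.** *Let $n\ge2$ and $0\le\beta<1$, and let $h$ be a psh form on the tangent bundle of $\mathbb P^n\setminus D$. Suppose that near every smooth point of $D$ there are coordinates with $D=\{z_1=0\}$ and*

$$
h(\partial_1,\partial_1)=O(|z_1|^{-2\beta}),\qquad h(\partial_j,\partial_j)=O(1)\quad(j\ge2).\tag{2}
$$

*Then $h=0$.*

*Proof.* By (2), near a smooth point of $D$ every holomorphic vector field has norm $O(|z_1|^{-\beta})$, and those tangent to $D$ have bounded norm.

Let $\sigma:(\mathbb P^1)^n\to\mathbb P^n$ be the finite map that extends

$$(p_1,\dots,p_n)\longmapsto\Big[\prod_i(T-p_i)\Big].$$

It is a local biholomorphism where the $p_i$ are distinct. Put $e_i=d\sigma(\partial/\partial p_i)$. This is a holomorphic section of $\sigma^*T_{\mathbb P^n}$ on $\{p_i\ne\infty\}$. Since $\sigma$ is symmetric,

$$e_1=e_2\quad\text{on }\{p_1=p_2\ne\infty\}.\tag{3}$$

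Write $q=p_2$ and $b=(p_1,p_3,\dots,p_n)$. Let $q$ range over $\mathbb P^1$. Let $b$ range over a polydisc $B\subset\mathbb C^{n-1}$ on which its entries are distinct and lie outside $\Sigma$. The preimage of $D$ in $B\times\mathbb P^1$ is $B\times\Sigma$.

We keep the letter $h$ for the induced form on $\sigma^*T_{\mathbb P^n}$ over $B\times(\mathbb P^1\setminus\Sigma)$. It is locally bounded, and psh off the ramification divisor of $\sigma$. Hence it is psh.

*Step 1: the norm of $e_1$ is independent of $q$.* Along $B\times\Sigma$, the map $\sigma$ is a local biholomorphism and takes values in the smooth locus of $D$. The field $e_1$ is tangent to $D$ there. So $h(e_1,e_1)$ is locally bounded, hence psh, on all of $B\times\mathbb P^1$. By the maximum principle on the compact fibres,

$$h(e_1,e_1)=\lambda(b).$$

*Step 2: the covector $h(\cdot,e_1)$ is holomorphic in $q$.* Work locally on $B\times(\mathbb P^1\setminus\Sigma)$, replacing $q$ by $1/q$ near infinity. For a holomorphic section $s$, put $u_s=h(s,e_1)$. By Step 1, for every $\varepsilon\in\mathbb C$ we have, as distributions,

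$$
0\le\partial_q\partial_{\bar q}\,h(e_1+\varepsilon s,e_1+\varepsilon s)
=2\operatorname{Re}\big(\varepsilon\,\partial_q\partial_{\bar q}u_s\big)+|\varepsilon|^2\,\partial_q\partial_{\bar q}h(s,s).
$$

Pair with a nonnegative test function, divide by $|\varepsilon|$, and let $\varepsilon\to0$ along each ray. This gives $\partial_q\partial_{\bar q}u_s=0$. The same holds for the section $qs$, so

$$0=\partial_q\partial_{\bar q}(q\,u_s)=\partial_{\bar q}u_s.$$

Now apply Fubini's theorem and Weyl's lemma. For almost every $b$, the covector $h(\cdot,e_1)$ agrees almost everywhere on $\{b\}\times(\mathbb P^1\setminus\Sigma)$ with a holomorphic section $\xi_b$ of $\sigma^*\Omega^1_{\mathbb P^n}$. For almost every $b$, the identity $\xi_b(e_1)=\lambda(b)$ holds for almost every $q$, hence for every $q\notin\Sigma$.

*Step 3: vanishing.* Pull $\xi_b$ back by the map $q\mapsto\sigma(b,q)$. The result is a holomorphic one-form on $\mathbb P^1\setminus\Sigma$, equal to $\xi_b(e_2)\,dq$ for finite $q$. Near $a\in\Sigma$, the Cauchy–Schwarz inequality gives

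$$|\xi_b(e_2)|\le\lambda(b)^{1/2}\,h(e_2,e_2)^{1/2}=O(|q-a|^{-\beta}).$$

Since $\beta<1$, the form extends holomorphically to $\mathbb P^1$. It is therefore zero. Evaluating at $q=p_1$ and using (3), we obtain

$$\lambda(b)=\xi_b(e_1)=\xi_b(e_2)=0.$$

So $h(e_1,e_1)=0$ almost everywhere on $(\mathbb P^1)^n$. By symmetry the same holds for each $e_i$. The $e_i$ form a frame on a dense Zariski open set, so $h=0$. ∎

## 4. Proofs of Theorem A and Corollary B

Choose disjoint sets $\Sigma_1,\dots,\Sigma_c\subset\mathbb Q$ with $|\Sigma_i|=d_i$. Let $\Sigma$ be their union, and let $D$ be as in Section 3. Put

$$P_i(x)=\prod_{a\in\Sigma_i}x(a).$$

This is a form of degree $d_i$ in the coefficients of $x$.

By Bertini's theorem, choose forms $P_{i,k}\to P_i$ with rational coefficients such that, for each $k$, the hypersurfaces $\{P_{i,k}=0\}$ are smooth and their sum $D_k$ is a simple normal crossing divisor. Define

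$$X_k=\{[x:w]\in\mathbb P^{n+c}:\ w_i^{d_i}=P_{i,k}(x),\ \ 1\le i\le c\}.$$

The projection $[x:w]\mapsto[x]$ is the quotient of $X_k$ by $G=\prod_i\mu_{d_i}$, and it is unramified off $D_k$.

Near a point of $\mathbb P^n$, include among the local coordinates $z_j$ those dehomogenized $P_{i,k}$ that vanish at the point. This shows that $X_k$ is a smooth complete intersection, with local coordinates $u_j$ in which the projection is

$$z_j=u_j^{m_j}.\tag{4}$$

Here $m_j=d_i$ if $z_j=P_{i,k}$, and $m_j=1$ for the remaining coordinates.

**Proposition 3.** *For all large $k$, the only psh form on $T_{X_k}$ is zero.*

*Proof.* Suppose not. After passing to a subsequence, each $T_{X_k}$ has a nonzero psh form. The sum of its $G$-translates descends to a nonzero psh form $h_k$ on the tangent bundle of $\mathbb P^n\setminus D_k$. Put

$$W_k=\prod_i|P_{i,k}|^{2-2/d_i},\qquad W=\prod_i|P_i|^{2-2/d_i},\qquad\delta=\sum_i(d_i-1).$$

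By (4), $\partial/\partial z_j=(m_ju_j^{m_j-1})^{-1}\partial/\partial u_j$. This has two consequences for each fixed $k$.

1. In every affine chart, $W_kh_k$ is locally bounded across $D_k$.
2. A holomorphic vector field $\zeta$ tangent to $D_k$ lifts holomorphically to $X_k$. So $h_k(\zeta,\zeta)$ is locally bounded, and hence psh, across $D_k$.

The function $W_k$ is homogeneous of degree $2\delta$, so $W_kh_k$ defines a Hermitian form on the fixed bundle $T_{\mathbb P^n}(-\delta)$. Off $D_k$ we can write locally $W_k=|F|^2$ with $F$ holomorphic, and then $W_kh_k(s,s)=h_k(Fs,Fs)$. Together with item 1, this shows that $W_kh_k$ is a psh form on all of $\mathbb P^n$.

Rescale the $h_k$ and apply Lemma 1 to the constant family. We may then assume that the $W_kh_k$ are uniformly bounded and converge weakly to a nonzero bounded form, which we write as $Wh$.

On compact subsets of $\mathbb P^n\setminus D$ we have $W_k\to W>0$ uniformly. So $h_k\to h$ weakly there, with uniform bounds. Thus $h$ is a nonzero psh form on the tangent bundle of $\mathbb P^n\setminus D$. Boundedness of $Wh$ gives the first estimate in (2), with $\beta=\max_i(1-1/d_i)<1$.

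For the second estimate, take a smooth point of $D$, lying on $\{P_i=0\}$. Choose a small closed coordinate polydisc $\Delta$ of radius $r$ around it, with $z_1=P_i$, on which the other $P_l$ do not vanish. For $j\ge2$ and large $k$, put

$$\zeta_k=\partial_j-\frac{\partial_jP_{i,k}}{\partial_1P_{i,k}}\,\partial_1 .$$

This field is holomorphic on $\Delta$ and tangent to $D_k$, and $\zeta_k\to\partial_j$ uniformly.

By item 2, the functions $h_k(\zeta_k,\zeta_k)$ are psh on $\Delta$. They are uniformly bounded on $\{|z_1|\ge r/2\}$, where $W_k$ is uniformly bounded below. By the maximum principle in $z_1$, they are uniformly bounded on $\Delta$. Passing to the limit gives $h(\partial_j,\partial_j)=O(1)$.

Proposition 2 now gives $h=0$, a contradiction. ∎

**Proof of Theorem A.** Let $\mathcal U\subset\mathcal P$ be the set of parameters for which $T_X$ has no nonzero psh form. By Lemma 1 applied to the relative tangent bundle of the universal family, the complement of $\mathcal U$ is closed. By Proposition 3, $\mathcal U$ contains a rational point. By (1), no member of $\mathcal U$ has a Hermitian metric with $\mathrm{HBC}\le0$. Dually, no member has a Griffiths-semipositive metric on its cotangent bundle.

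A Euclidean neighbourhood of a rational point of affine space contains a Zariski dense set of rational points. In the degree ranges of Xie and Brotbek, $\Omega^1_X$ is ample on a nonempty Zariski open subset of $\mathcal P$. That subset therefore contains rational points of $\mathcal U$. ∎

**Proof of Corollary B.** Take $c\ge3n-1$ and $d_1=\dots=d_c$ large. Let $\mathcal V\subset\mathcal P$ be the set on which the induced Fubini–Study metric has $\mathrm{HBC}<0$. It is Euclidean open, and it is nonempty by Mohsen's theorem.

A countable union of hypersurfaces has empty interior. So each of $\mathcal V$ and $\mathcal U$ contains a point whose coordinates are algebraically independent over $\mathbb Q$. Some automorphism of $\mathbb C$ carries the first point to the second. Let $X$ and $X'$ be the corresponding varieties.

The bundle $\Omega_X^1$ is ample, so its conjugate $\Omega^1_{X'}$ is ample too. Finally, the locus in $\mathcal P$ with ample cotangent bundle is Zariski open, hence connected. ∎

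## 5. Nonpositively curved surfaces cannot collapse onto $\mathbb P^1$

We turn to Theorem C. The obstruction is the following inequality, in which $\omega_h$ denotes the $(1,1)$-form of $h$.

**Proposition 4.** *Let $(Z,\alpha)$ be a compact connected Kähler surface, and let $f:Z\to\mathbb P^1$ be a holomorphic map with finitely many critical points. Put $\varphi=f^*\omega_{\rm FS}$. There is $\kappa>0$ such that every Hermitian metric $h$ on $Z$ with $\mathrm{HSC}\le0$ satisfies*

$$\int_Z\omega_h\wedge\varphi\ \ge\ \kappa\int_Z\omega_h\wedge\alpha.$$

*Proof.* If $\mathrm{HSC}(h)\le0$, then $h(\gamma',\gamma')$ is subharmonic for every holomorphic disc $\gamma$. This is (1) applied to the section $\gamma'$ of $\gamma^*T_Z$.

We first bound $h$ by its mass. In a relatively compact coordinate ball $\mathbb B_3$, take $x,a\in\mathbb B_1$ and a Euclidean unit vector $v$. The disc $\gamma(t)=x+tv+t^2a$ has $|\gamma'|\le3$ for $|t|\le1$, so

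$$h_x(v,v)\le\frac9{2\pi}\int_0^{2\pi}(\operatorname{tr}h)\big(x+e^{i\theta}v+e^{2i\theta}a\big)\,d\theta.$$

Averaging over $a\in\mathbb B_1$ gives $h_x(v,v)\le C\int_{\mathbb B_3}\operatorname{tr}h$. Covering $Z$ by finitely many such charts, we get

$$\sup_Z\operatorname{tr}_\alpha\omega_h\le C'\int_Z\omega_h\wedge\alpha,\tag{5}$$

with $C'$ independent of $h$.

Suppose the proposition fails. Then there are metrics $h_k$ with $\mathrm{HSC}\le0$ such that $\int\omega_{h_k}\wedge\alpha=1$ and $\int\omega_{h_k}\wedge\varphi\to0$. By (5), a subsequence converges weak-$*$ to a bounded semipositive form $h\ne0$, and $\omega_h\wedge\varphi=0$ almost everywhere. So $h$ vanishes on $\ker df$. On $\{f\ne\infty,\ df\ne0\}$ we can therefore write

$$h=\lambda\,|df|^2,$$

with $\lambda\ge0$ locally bounded.

Use local coordinates $(f,y)$. For every constant vector $v=(v_1,v_2)$, straight discs give $\partial_v\partial_{\bar v}h_k(v,v)\ge0$. In the limit, $|v_1|^2\,\partial_v\partial_{\bar v}\lambda\ge0$ as a distribution. Thus $\partial_v\partial_{\bar v}\lambda\ge0$ when $v_1\ne0$, and by continuity for all $v$. So $\lambda$ is psh. Psh functions extend across isolated points of a surface, so $\lambda$ is psh on $\{f\ne\infty\}$.

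In the same way, $h=\lambda'\,|d(1/f)|^2$ with $\lambda'$ psh on $\{f\ne0\}$. In particular $\lambda'$ is bounded near $f^{-1}(\infty)$. Hence $\lambda=|f|^{-4}\lambda'$ tends to $0$ as $f\to\infty$. The maximum principle gives $\lambda=0$, contradicting $h\ne0$. ∎

Compact ball quotients exist in every dimension [Bo]. They are projective and carry Kähler metrics with $\mathrm{HBC}<0$.

**Lemma 5.** *There is a smooth connected projective surface $Z$ with a Kähler metric of negative HBC and a morphism $f:Z\to\mathbb P^1$ with finitely many critical points.*

*Proof.* Let $\psi:M\to\mathbb P^3$ be a finite morphism from a compact three-dimensional ball quotient, and let $S\subset\mathbb P^3$ be its branch divisor. Take a general quadric $Q\simeq\mathbb P^1\times\mathbb P^1$. By Bertini's theorems, $Z=\psi^{-1}(Q)$ is smooth and connected, and $Q$ meets each component of $S$ in an irreducible curve. That curve has bidegree $(e,e)$ with $e>0$, so no line of $Q$ lies in $S$.

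Let $f$ be the composite of $Z\to Q$ with the first projection. Suppose that $df$ vanishes along an irreducible curve $\Gamma$. Then $f$ is constant on $\Gamma$, so $\psi(\Gamma)$ is a line of $Q$. This line is not in $S$, so $Z\to Q$ is a local isomorphism at a general point of $\Gamma$. Then $df\ne0$ at that point, a contradiction. The metric is induced from $M$. ∎

## 6. Negatively curved manifolds containing a given surface

The next lemma is a Hermitian version, in arbitrary codimension, of the patching argument in [Wa, Proposition 1.6].

**Lemma 6.** *Let $\mu:X\to M$ be holomorphic, where $X$ is compact and $M$ has a Hermitian metric $g$ with $\mathrm{HBC}<0$. Suppose that $\mu$ is an immersion outside a compact complex submanifold $Z$, and that $T_Z$ and $N_{Z/X}$ admit Griffiths-negative metrics. Then $X$ has a Hermitian metric with $\mathrm{HBC}<0$.*

*Proof.* Split $T_X|_Z=T_Z\oplus N_{Z/X}$ smoothly. Its $\bar\partial$-operator is upper triangular. Conjugation by $\operatorname{diag}(t,1)$ multiplies the off-diagonal term by $t$ and gives an isomorphic holomorphic bundle. For small $t>0$, the curvature of the direct sum metric is close to that of the split bundle. So $T_X|_Z$ has a Griffiths-negative metric. Extend it to a smooth Hermitian metric $h_0$ on $X$.

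Let $\rho$ be a smooth function equal, near $Z$, to the squared distance to $Z$. At points of $Z$ we have $\rho_{u\bar u}\ge0$, with equality exactly for $u\in T_Z$. At these points the curvature of $h_1=e^{K\rho}h_0$ is

$$R^{h_0}(u,\bar u,v,\bar v)-K\rho_{u\bar u}\,|v|^2_{h_0}.$$

Consider the compact set of pairs of unit vectors $(u,v)$ over $Z$. The first term is negative wherever $\rho_{u\bar u}=0$. So for large $K$ the whole expression is negative on this set. Hence $h_1$ has $\mathrm{HBC}<0$ on an open neighbourhood $U$ of $Z$.

Put $h=\mu^*g+\varepsilon h_1$ with $\varepsilon>0$. On $U$ this metric is induced by the graph immersion

$$(\mu,\mathrm{id}):U\longrightarrow(M,g)\times(U,\varepsilon h_1).$$

On a pair of nonzero vectors tangent to the graph, the ambient curvature is the sum of a nonpositive term and a negative term. So $h$ has $\mathrm{HBC}<0$ on $U$ for every $\varepsilon>0$.

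On the compact set $X\setminus U$, the form $\mu^*g$ is already a metric with $\mathrm{HBC}<0$. The same is then true of $h$ there for small $\varepsilon$. ∎

**Proposition 7.** *Let $Z$ be a smooth connected projective surface with a Hermitian metric of negative HBC. Let $L$ be a very ample line bundle on $Z$, and let $n\ge4$. Then $Z$ embeds in a smooth connected projective $n$-fold $X$ such that*

1. *$X$ has a Hermitian metric with $\mathrm{HBC}<0$;*
2. *the image of $H^2(X,\mathbb R)\to H^2(Z,\mathbb R)$ lies in $\mathbb R\,c_1(L)$.*

*Proof.* We use two standard forms of Bertini's theorem. Suppose a finite-dimensional space of sections generates a bundle of rank $e$ on a smooth variety. Then a general member is transverse to the zero section. Also, $j$ general members have rank $\min(j,e)$ outside a set of codimension at least $|e-j|+1$.

Embed $Z\subset\mathbb P^N$ by $L$, and put $r=n+1$.

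*Step 1: an ambient manifold in which $\mathbb P^N$ is contracted.* Let $M$ be a compact ball quotient of dimension $r(N+1)$, and let $A$ be very ample on $M$. Choose general sections

$$\Phi_1,\dots,\Phi_r\in H^0(M,A)\otimes\mathbb C^{N+1}.$$

The section $\Phi=(\Phi_1,\dots,\Phi_r)$ has a finite nonempty set of zeros, all nondegenerate. Define

$$Y'=\{(x,\ell)\in M\times\mathbb P^N:\ \Phi_j(x)\in A_x\otimes\ell\ \text{ for all }j\}.$$

This is the zero locus of the induced section of $\big(A\boxtimes(\mathcal O^{N+1}/\mathcal O(-1))\big)^{\oplus r}$, and sections of this kind generate that bundle. So $Y'$ is smooth of dimension $N+r$. Let $\mu:Y'\to M$ be the projection. Where some $\Phi_j(x)\ne0$, we have $\ell=[\Phi_j(x)]$, so $\mu$ is an immersion there.

Fix a zero $o$ of $\Phi$. Put $P=\{o\}\times\mathbb P^N$, and let $Y$ be the component of $Y'$ containing $P$. After trivializing $A$, the components of $\Phi$ are local coordinates at $o$. They identify a neighbourhood of $P$ in $Y$ with a neighbourhood of the zero section of $\mathcal O(-1)^{\oplus r}$. In particular,

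$$N_{P/Y}\simeq\mathcal O(-1)^{\oplus r}.$$

The set $E=Y\cap\mu^{-1}\{\Phi=0\}$ is a finite union of copies of $\mathbb P^N$, and $\mu$ is an immersion on $Y\setminus E$. We regard $Z$ as a submanifold of $P$.

*Step 2: cutting down.* Choose a very ample $H$ on $Y$ such that $\mathcal I_Z\otimes H$ is globally generated. Take general sections $s_1,\dots,s_{N+1}$ of this sheaf, and put

$$Y_j=\{s_1=\dots=s_j=0\},\qquad X=Y_{N+1}.$$

We check three properties.

(a) *Each $Y_j$ is smooth of codimension $j$.* Off $Z$ this is Bertini's theorem. Along $Z$, the differentials $ds_i$ are general members of a space that generates $N^*_{Z/Y}\otimes H$, a bundle of rank $N+n-1$. The first $j$ of them are dependent only in codimension at least $N+n-j\ge n-1\ge3$. Since $\dim Z=2$, they are independent everywhere on $Z$. In particular $\dim X=n$.

(b) *$X\cap E=Z$ as sets.* The linear system has no base points on $E\setminus Z$, which has dimension $N$. So $N+1$ general members have no common zero there.

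(c) *$T_X\cap T_P=T_Z$ at every point of $Z$.* The restrictions $ds_i|_{T_P}$ are $N+1$ general members of a space that generates $N^*_{Z/P}\otimes H$, a bundle of rank $N-2$. They fail to span it only in codimension at least $4$, hence nowhere on $Z$.

*Step 3: conclusion.* By (b), $\mu|_X$ is an immersion off $Z$. By (c), $N_{Z/X}$ is a subbundle of $N_{P/Y}|_Z=(L^{-1})^{\oplus r}$, so it is Griffiths negative. Lemma 6 gives assertion 1.

By (a), $X$ is obtained from $Y$ by successively taking smooth ample divisors, each of dimension at least $4$. By the Lefschetz hyperplane theorem, $X$ is connected and $H^2(Y,\mathbb R)\to H^2(X,\mathbb R)$ is an isomorphism. Restriction from $Y$ to $Z$ factors through $H^2(P,\mathbb R)=\mathbb R\,c_1(\mathcal O(1))$. This gives assertion 2. ∎

**Proof of Theorem C.** Take $f:Z\to\mathbb P^1$ from Lemma 5, and put $F=f^*\mathcal O(1)$. Fix a very ample line bundle $L_0$ on $Z$ and a Kähler form $\alpha\in c_1(L_0)$. Normalize $\varphi=f^*\omega_{\rm FS}$ to represent $c_1(F)$, and let $\kappa$ be given by Proposition 4.

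For $m\ge0$ the bundle $L=L_0\otimes F^{m}$ is very ample. Since $F\cdot F=0$ and $L_0\cdot F>0$, we can fix $m$ so large that

$$\frac{L\cdot F}{L\cdot L_0}=\frac{L_0\cdot F}{L_0\cdot L_0+m\,L_0\cdot F}<\kappa.\tag{6}$$

Let $X\supset Z$ be given by Proposition 7 for this $L$. It has a Hermitian metric with $\mathrm{HBC}<0$.

Suppose that $\omega$ is a pluriclosed metric on $X$ with $\mathrm{HSC}\le0$. The form $\partial\omega$ is $d$-closed and $\partial$-exact. By the $\partial\bar\partial$-lemma, $\partial\omega=\partial\bar\partial\eta$ for some $(1,0)$-form $\eta$; if $\omega$ is Kähler, take $\eta=0$. Then

$$\theta=\omega-\bar\partial\eta-\partial\bar\eta$$

is a closed real $(1,1)$-form. By Proposition 7, $[\theta|_Z]=t\,c_1(L)$ for some real $t$. Stokes' theorem gives

$$\int_Z\omega\wedge\varphi=t\,L\cdot F,\qquad\int_Z\omega\wedge\alpha=t\,L\cdot L_0 .$$

The second identity shows that $t>0$. The metric $\omega|_Z$ has $\mathrm{HSC}\le0$, so Proposition 4 gives $L\cdot F\ge\kappa\,L\cdot L_0$. This contradicts (6). ∎
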